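\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,enumerate,hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\srk}{srk}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\Zh}{\widehat{\Z}{}'(1)}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\defi}[1]{\emph{\textsf{#1}}}

\begin{document}

\title{Tame fundamental groups and the moduli of punctured elliptic curves}
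\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
We consider curves of genus one with $n\geq 1$ punctures over arbitrary algebraically closed fields of odd characteristic. We prove that there is an open homomorphism between the tame fundamental groups of two such curves if and only if the second curve is a specialization of the first. In genus one and odd characteristic, this settles the weak Hom-version conjecture of Yang and the weak Isom-version conjecture of Tamagawa, including at the non-closed points of moduli. The proof converts a polynomial equation on the moduli space into a drop in a generalized Hasse--Witt invariant of a cyclic cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

In characteristic zero, the geometric fundamental group of a curve depends only on its genus and its number of punctures. In characteristic $p$ it also depends on the moduli. The first instance is the Legendre curve
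\[ y^2=t(t-1)(t-\lambda) \]
for $p$ odd. It has a connected \'etale cyclic cover of degree $p$ exactly when the truncated hypergeometric series $\sum_i\binom{(p-1)/2}{i}^2\lambda^i$ is nonzero. So the fundamental group can tell whether this particular polynomial vanishes. One may ask whether it can do the same for \emph{every} polynomial in the moduli.

Let $M_{g,n}$ be the coarse moduli space over $\F_p$ of smooth projective curves of genus $g$ with $n$ unordered marked points, where $2g-2+n>0$. A point $\fq\in M_{g,n}$, not necessarily closed, gives a punctured curve over any algebraically closed extension of its residue field. The tame fundamental group of this curve depends only on $\fq$, and we denote it by $\Pi(\fq)$. When $\fq_2$ lies in the closure of $\fq_1$, Grothendieck's specialization theorem provides a surjection $\Pi(\fq_1)\to\Pi(\fq_2)$ \cite[Expos\'e XIII]{SGA1}.

Tamagawa's \defi{weak Isom-version conjecture} \cite[Conjecture 2.2]{T02} predicts that $\Pi(\fq_1)\simeq\Pi(\fq_2)$ only if $\fq_1=\fq_2$. The stronger \defi{weak Hom-version conjecture}, formulated by Yang (see Hu--Yang--Zong \cite[\S 2.1]{HYZ}), predicts that an open continuous homomorphism $\Pi(\fq_1)\to\Pi(\fq_2)$ exists only if $\fq_2$ lies in the closure of $\fq_1$. It is the part of Yang's homeomorphism conjecture \cite{Y} that concerns smooth curves.

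\subsection{Results}

Throughout, $p$ is an odd prime. We prove both conjectures in genus one, for any number of punctures.

\begin{thm}\label{thm:main}
Let $n\geq1$ and let $\fq_1,\fq_2\in M_{1,n}$ be arbitrary points. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item The point $\fq_2$ lies in the Zariski closure of $\fq_1$.
\item There is an open continuous homomorphism $\Pi(\fq_1)\to\Pi(\fq_2)$.
\item Every finite quotient of $\Pi(\fq_2)$ is a quotient of $\Pi(\fq_1)$.
\end{enumerate}
\end{thm}

Thus the Zariski topology of $M_{1,n}$ can be read off from the finite groups that occur as Galois groups of tame covers.

\begin{cor}\label{cor:isom}
Let $U$ and $U'$ be hyperbolic curves over algebraically closed fields of characteristic $p$, with $U$ of type $(1,n)$. Then $\pi_1^{\mathrm t}(U)\simeq\pi_1^{\mathrm t}(U')$ if and only if $U'$ has type $(1,n)$ and defines the same point of $M_{1,n}$ as $U$. In particular, a specialization homomorphism between two distinct points of $M_{1,n}$ is never injective.
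\end{cor}

The proof studies one character eigenspace of a cyclic cover at a time. On such an eigenspace, a power of the Cartier operator $C$ acts as $\xi\mapsto C^e(F\xi)$ for a function $F$. The stable rank of this operator cannot increase along a surjection of fundamental groups (Proposition \ref{prop:ineq}). We first encode the marked curve in the coefficients of a polynomial (Proposition \ref{prop:recover}). We then write a relation among these coefficients as a determinant, and construct $F$ on a Kummer cover of the Legendre curve so that the stable rank drops exactly when the determinant vanishes (Theorem \ref{thm:relations}).

There are two main obstacles. First, the Kummer cover has large genus, so a character is not determined by its ramification. We must prove that the characters we use are respected by the surjection (Proposition \ref{prop:matched}). Second, forms with poles at the moving punctures also contribute to the stable rank. We arrange for all of them to survive on the second curve (Lemma \ref{lem:B}), so that they cannot hide the drop.

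The argument does not treat $p=2$ or genus $g\geq2$.

\subsection{Precise comparison to previous results}

Tamagawa \cite[Theorem 0.2]{T03} proved the weak Isom-version conjecture when $\fq_1$ is a closed point of $M_{0,n}$. Hu--Yang--Zong \cite[Theorem 1.1]{HYZ} proved the weak Hom-version conjecture in the same case, and they single out non-closed points as a further difficulty \cite[\S 2.2]{HYZ}. Sarashina \cite{Sar} showed that a once-punctured elliptic curve over $\Fbar$ is determined as a scheme by its \'etale fundamental group. Yang \cite{Y} proved the homeomorphism conjecture for type $(0,4)$, and for type $(1,1)$ in a sequel announced there. These are the two types with a one-dimensional moduli space. The space $M_{1,n}$ has dimension $n$, and to our knowledge Theorem \ref{thm:main} is new for every $n\geq2$.

In arbitrary genus, work of Raynaud, Pop--Sa\"idi, and Tamagawa shows that specialization from a non-closed point to a \emph{closed} point is not injective, and that only finitely many closed points share a fundamental group; see \cite{T04}. Sa\"idi--Tamagawa \cite{ST} show that the group is not constant in a non-isotrivial family. These results do not separate, for example, the generic points of two given curves in $M_{1,2}$.

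We rely on the theorem of Tamagawa, Hu--Yang--Zong, and Yang that a surjection respects inertia groups and their field structures (Theorem \ref{thm:inertia}). The idea of detecting equations through generalized Hasse--Witt invariants of Kummer covers is due to Tamagawa \cite{T03}, who used it for linear equations in genus zero. To reach equations of any degree, we use Valiant's theorem that every polynomial is a determinant \cite{Val}.

\section{Surjections and the Cartier operator}

In this section, we extract a numerical inequality from a surjection of tame fundamental groups.

\subsection{Setup}

Let $Y$ be a smooth projective curve over an algebraically closed field $k$ of characteristic $p$. The Cartier operator $C$ acts additively on rational differential forms \cite{Ser}. Its kernel consists of the exact forms, it satisfies $C(f^p\xi)=fC(\xi)$, and
\[ C(f^j\,\dd f/f)=\begin{cases} f^{j/p}\,\dd f/f,&\text{if $p\mid j$;}\\ 0,&\text{otherwise.}\end{cases} \]
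It commutes with separable pullback, and it preserves rationality over a finite field of definition.

For $F\in k(Y)^\times$, write $C^eF$ for the operator $\xi\mapsto C^e(F\xi)$. Then
\begin{equation}\label{eq:compose}
(C^{e'}F')\circ(C^eF)=C^{e+e'}\bigl((F')^{p^e}F\bigr).
\end{equation}
Put $\ell_P(\xi)=\ord_P(\xi)+1$. Tame pullback multiplies $\ell_P$ by the ramification index, and
\begin{equation}\label{eq:local}
\ell_P\bigl(C^e(F\xi)\bigr)\geq\frac{\ell_P(\xi)+\ord_PF}{p^e},\qquad \Res_P(C\xi)=(\Res_P\xi)^{1/p}.
\end{equation}
We use three consequences freely. If $F$ is regular at $P$, then $C^eF$ preserves regularity at $P$. If $F$ is invertible at $P$, then $C^eF$ takes a simple pole with residue $a$ to a simple pole with residue $(F(P)a)^{1/p^e}$. Finally, a high power of $C$ makes all poles of a given form at most simple.

Let $T$ be a $p^{-e}$-linear endomorphism of a finite-dimensional $k$-vector space $V$. Its \defi{stable rank} $\srk(T\,|\,V)$ is the rank of a high iterate of $T$. It equals the dimension over $\F_{p^e}$ of the space of fixed vectors.

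\subsection{Corresponding covers}

Let $U_1,U_2$ be affine hyperbolic curves of the same type $(g,n)$ over algebraically closed fields $k_1,k_2$. Let $\phi\colon\Pi_1\to\Pi_2$ be a continuous surjection of their tame fundamental groups. We call the points above the punctures \defi{cusps}. The inertia group of a cusp is canonically isomorphic to $\Zh=\varprojlim_{p\nmid m}\mu_m$. Distinct cusps of the universal tame cover have distinct inertia groups \cite[Lemma 5.1]{T03}.

\begin{thm}[{\cite[Theorem 0.4]{Y}; see also \cite{HYZ}, and \cite{T03} for isomorphisms}]\label{thm:inertia}
The map $\phi$ sends each inertia group of $\Pi_1$ onto an inertia group of $\Pi_2$, and every inertia group of $\Pi_2$ arises in this way. For each inertia group, the induced bijection between the roots of unity of $k_1$ and $k_2$ extends to a field isomorphism between the algebraic closures of $\F_p$ in $k_1$ and $k_2$.
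\end{thm}

This field isomorphism is the same for all cusps. Indeed, it is unchanged by conjugation, and the relations among the $n$ inertia groups in the prime-to-$p$ abelianization form the diagonal copy of $\Zh$. We use it to identify the two copies of $\Fbar$.

Let $H_2\subseteq\Pi_2$ be open and let $H_1=\phi^{-1}(H_2)$. We say that the associated smooth projective curves $Y_1,Y_2$ are \defi{corresponding covers}. The cusps above a puncture with inertia group $I$ are indexed by $H_i\backslash\Pi_i/I$. So $\phi$ gives a bijection between the cusps of $Y_1$ and $Y_2$, compatible with ramification indices and deck transformations. The two curves therefore have the same type. Consequently the surjection $H_1\to H_2$ is an isomorphism on prime-to-$p$ abelianizations, and we identify the prime-to-$p$ characters of $H_1$ and $H_2$. We speak of \emph{side $1$} and \emph{side $2$}, and omit the index in statements that apply to both.

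A function $F$ with divisor supported on the cusps has a Kummer character $\kappa(F)\colon H\to\Zh$. On the inertia group at $P$, this character is multiplication by $\ord_PF$.

\begin{defn}
A \defi{pair of units} $F=(F_1,F_2)$ consists of functions $F_i\in k_i(Y_i)^\times$ whose divisors are supported on the cusps and correspond. Its \defi{defect} is the unramified character
\[ \delta(F)=\kappa(F_2)-\kappa(F_1)\colon\pi_1(Y_2)\to\Zh. \]
We say that $F$ is \defi{matched} if $\delta(F)=0$.
\end{defn}

The defect depends only on the divisor of $F$. It is additive, it commutes with deck transformations and with pullback, and it lies in a torsion-free group.

\subsection{An inequality of stable ranks}

Let $\Sigma$ be a nonempty set of cusps, and let $F$ be a pair of units. Let $q=p^e$, and suppose that
\begin{equation}\label{eq:small}
\text{the poles of $F$ lie in $\Sigma$, and $|\ord_PF|<q-1$ for all $P$.}
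\end{equation}
Let $\delta_q\colon\pi_1(Y_2)\to\mu_{q-1}$ be the reduction of $\delta(F)$, and let $Y_2'\to Y_2$ be the \'etale cyclic cover that it cuts out. Put
\[ V_1=H^0(Y_1,\Omega(\Sigma)),\qquad V_2=H^0(Y_2',\Omega(\Sigma))^{\delta_q}. \]
Here the superscript denotes the eigenspace, and we write $\Sigma$ also for its reduced preimage in a cover. By \eqref{eq:local}, the operator $C^eF_i$ preserves $V_i$. If $F$ is matched, then $V_2=H^0(Y_2,\Omega(\Sigma))$.

\begin{prop}\label{prop:ineq}
We have $\srk(C^eF_1\,|\,V_1)\geq\srk(C^eF_2\,|\,V_2)$.
\end{prop}

\begin{proof}
Let $\chi$ be the reduction of $\kappa(F_1)$ to $\mu_{q-1}$. Choose corresponding abelian covers $\widetilde Y_i\to Y_i$, with group $G$ of order prime to $p$, through which $\chi$ and $\delta_q$ factor. On $\widetilde Y_i$ there is a function $z_i$ with $z_i^{q-1}=F_i$. The group $G$ acts on $z_1$ by $\chi$ and on $z_2$ by $\chi\delta_q$, and
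\[ C^e(\xi/z_i)=C^e(F_i\xi)/z_i. \]

We claim that $\xi\mapsto\xi/z_i$ identifies the fixed vectors in $V_i$ with the $C^e$-fixed vectors in the $\chi^{-1}$-eigenspace of $H^0(\widetilde Y_i,\Omega(\Sigma))$. The form $\xi/z_i$ has the permitted poles exactly when $\ell_P(\xi)\geq\ord_PF/(q-1)$ for all $P$, with strict inequality for $P\notin\Sigma$. By \eqref{eq:small}, these inequalities imply $\xi\in V_i$. Conversely, a fixed vector of $V_i$ satisfies the weak inequalities by \eqref{eq:local}. It satisfies the strict ones because $\ell_P(\xi)\geq1$ outside $\Sigma$. This proves the claim.

So the stable rank on side $i$ is the multiplicity of $\chi^{-1}$ in $\Lambda_i\otimes\Fbar$, where $\Lambda_i$ is the $\F_p[G]$-module of $C$-fixed forms in $H^0(\widetilde Y_i,\Omega(\Sigma))$. Residues, Serre duality, and Artin--Schreier theory give an exact sequence of $G$-modules
\[ 0\to\pi_1(\widetilde Y_i)^{\mathrm{ab}}/p\to\Lambda_i\to\F_p[\Sigma]\to\F_p\to0, \]
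with $\Sigma$ taken on $\widetilde Y_i$. The permutation modules agree on the two sides. On the first terms, $\phi$ induces a $G$-equivariant surjection, since inertia groups have order prime to $p$. The inequality follows because $p\nmid\#G$.
\end{proof}

\section{Kummer covers of the Legendre curve}

From now on $g=1$. In this section, we produce a supply of matched units. Write $E_i$ for the completion of $U_i$, and take a pair of corresponding punctures as the origins $O$.

\subsection{Units on the elliptic curve}\label{sec:units}

Let $M$ be a multiple of $4$ prime to $p$. The maps $[M]\colon E_i\to E_i$ are corresponding covers, since they are the maximal \'etale abelian covers of exponent $M$. Thus $\phi$ induces an isomorphism $E_1[M]\simeq E_2[M]$. The cusps form $n$ cosets of $E[M]$, and their bijection is equivariant for translation. After composing with a deck transformation, we may assume that $O$ corresponds to $O$ on the covers.

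A divisor supported on the cusps is \defi{balanced} if it has degree zero on each coset.

\begin{lem}\label{lem:balanced}
A balanced divisor is principal on side $1$ if and only if it is principal on side $2$. In that case, the resulting pair of units is matched.
\end{lem}

\begin{proof}
The sum of a balanced divisor under the group law lies in $E[M]$, and the two sums correspond. This gives the first assertion. Translations act trivially on the characters of $\pi_1(E_2)$, so all $M^2$ translates of the divisor have the same defect $\delta$. These translates add up to zero. Hence $M^2\delta=0$, and so $\delta=0$.
\end{proof}

Choose corresponding Legendre equations $y^2=t(t-1)(t-\lambda)$ for the sources of $[M]$. By this we mean that the points $W_0,W_1,W_\lambda$ where $t=0,1,\lambda$ correspond. By Lemma \ref{lem:balanced}, the units $t$, $t-1$, $t-\lambda$, and $y$ are matched. We put
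\[ \omega=\dd t/y,\qquad\theta=\dd t/t. \]

\subsection{Removing the odd forms}

Let $N$ be prime to $p$, and let $Y\to E$ be the cover $x^N=t$. It is connected because $t$ is not a proper power in $k(E)$. We call a function or form on $Y$ \defi{even} or \defi{odd} according to its sign under $(x,y)\mapsto(x,-y)$. The even forms are those pulled back from the $x$-line.

For $w\geq1$, let $\cN_w$ be the space of forms on $Y$ that have poles only above $t=0,1,\infty$, of order at most $w$. Put
\[ \eta_j=\frac{x^j\theta}{1-t}\qquad(1\leq j\leq N). \]
These are a basis for the forms on the $x$-line with at most simple poles along $\mu_N\cup\{\infty\}$. Such a form is determined by its residues along $\mu_N$. On the $x$-line, $\eta_j$ has residue $-\zeta^j$ at $\zeta\in\mu_N$. In particular,
\begin{equation}\label{eq:eta}
C(\eta_j)=\eta_{j'},\qquad\text{where } pj'\equiv j\pmod N.
\end{equation}

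\begin{lem}\label{lem:kill}
There are positive integers $\alpha,\beta,e$, depending only on $p,N,w$, with $p^e>2N(\alpha+\beta)$, such that $K=C^e\,t^\alpha(t-\lambda)^\beta$ has the following properties.
\begin{enumerate}[\upshape(a)]
\item $K$ maps $\cN_w$ into the span of $\eta_1,\dots,\eta_N$.
\item $K$ kills every form in $\cN_w$ that is odd or is regular above $t=1$.
\item There is $\varepsilon\in k^\times$ with $K\eta_j=\varepsilon\eta_j$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the operators $C^e\,t^\alpha(t-\lambda)^\beta$ with $\alpha,\beta\geq0$ and $q=p^e\equiv1\pmod N$. They are closed under composition. They preserve parity and each $\mu_N$-eigenspace, and they map $\cN_w$ into some $\cN_{w'}$ with $w'$ independent of $\lambda$.

An odd eigenform in $\cN_w$ has the shape $x^jf(t)\theta/y$, with $f\in k[t,t^{-1},(t-1)^{-1}]$ having poles of bounded order. We have
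\begin{equation}\label{eq:kill}
t^\alpha(t-\lambda)^{(q+1)/2}\,\frac{x^jf(t)\theta}{y}=\Bigl(\frac{t-\lambda}{y}\Bigr)^q x^jt^\alpha f(t)\bigl(t(t-1)\bigr)^{(q-1)/2}\theta.
\end{equation}
For large $q$, the function $f(t)(t(t-1))^{(q-1)/2}$ is a Laurent polynomial. Its exponents lie in an interval of length $q/2+O(1)$ that is independent of $f$, so they miss a class modulo $q$. As $N$ is prime to $q$, we can choose $\alpha$ so that no exponent of $x$ in $x^jt^\alpha f(t)(t(t-1))^{(q-1)/2}$ is divisible by $q$. Since $\theta=N\,\dd x/x$, the operator $C^e$ then kills \eqref{eq:kill}.

Doing this for the $N$ eigenspaces in turn, we kill all odd forms in $\cN_w$. Next multiply by a power of $t$ to remove the poles above $t=0$, and apply a high power of $C$. This gives (a) and the inequality for $p^e$. Since $t^\alpha(t-\lambda)^\beta$ takes the constant value $(1-\lambda)^\beta$ above $t=1$, the rest of (b) and (c) follows by comparing residues there.
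\end{proof}

\subsection{Units on the Kummer cover}

Now take $N=p^f-1$. The covers $Y_1,Y_2$ correspond because $t$ is matched, and $x$ is matched because $N\delta(x)=0$. With $y_0=y/x^{N/2}$, the curve $Y$ has the equation
\[ y_0^2=(x^N-1)(x^N-\lambda). \]
It has genus $N-1$, two points at infinity, and one point $b$ above $x=1$. Multiplying $x$ by a root of unity on side $2$, we arrange that the two points $b$ correspond. Then $x-\zeta$ is a pair of units for every $\zeta\in\mu_N$.

\begin{prop}\label{prop:matched}
The units $x-\zeta$ for $\zeta\in\mu_N$ are matched.
\end{prop}

\begin{proof}
Using deck transformations, it suffices to treat $x-1$. Let $\Sigma$ consist of $b$ and the two points at infinity. Let $K=C^{e_0}F_0$ be the operator of Lemma \ref{lem:kill} for $w=1$. For $0\leq a\leq p-2$ and $0\leq j<2N$, define
\[ T_{a,j}=\bigl(C^{e-e_0-1}\,y_0^j(x-1)^{-N}\bigr)\circ\bigl(C\,x^a(x-1)\bigr)\circ K=C^eF_{a,j}. \]
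By \eqref{eq:compose}, the finitely many units $F_{a,j}$ do not depend on $e$, and they all have the same defect
\[ \delta=p^{e_0}(1-pN)\,\delta(x-1). \]
Let $q=p^e$ be large enough that they all satisfy \eqref{eq:small}. We will show that the reduction $\delta_q$ is trivial. As this holds for all large $e$, it follows that $\delta=0$, and hence that $\delta(x-1)=0$.

On side $1$, Lemma \ref{lem:kill}(a) shows that $K$ maps $V_1$ into the line spanned by $\dd x/(x-1)$. Since $C(x^a\dd x)=0$, every $T_{a,j}$ vanishes on $V_1$.

Suppose that $\delta_q$ is nontrivial. Call $\xi\in V_2$ \emph{polar} if it has poles above $b$. Polar forms exist by Riemann--Roch. We claim that for each polar $\xi$, some $T_{a,j}\xi$ is polar.

The form $K\xi$ has at most simple poles, all above $\Sigma$, and it has nonzero residues above $b$. Write $K\xi=\psi\,\dd x/(x-1)$. The zeros of $\dd x/(x-1)$ are simple, and it has poles along $\Sigma$. So $\psi$ is a nonzero function on $Y_2'$ with at most simple poles. It is an eigenfunction for the nontrivial character $\delta_q^{1/p^{e_0}}$, hence nonconstant. Therefore $\psi$ is not a $p$th power.

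Write $\psi=\sum_{i=0}^{p-1}\psi_i^px^i$. Then for some $0\leq a\leq p-2$ we have
\[ \xi'=C\bigl(x^a(x-1)K\xi\bigr)=\psi_{p-1-a}\,\dd x\neq0. \]
This eigenform is regular except for at most simple poles above infinity. Counting degrees, its order above $b$ is at most $2N-2$. At $b$, the function $y_0$ has a simple zero and $x-1$ has a double zero. So $y_0^j(x-1)^{-N}\xi'$ has simple poles above $b$ for a suitable $j$, which proves the claim.

We now assume $k_2=\Fbar$. This is the only case used below. The general case follows from it by specializing $U_2$ to a closed point, since specialization preserves prime-to-$p$ characters and the Kummer characters of these units. Starting from one polar form, the claim produces an infinite sequence of polar forms. All of them are defined over a single finite field, so the sequence has a repetition. Thus a composite of some $m\geq1$ operators $T_{a,j}$ has a nonzero fixed vector in $V_2$.

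This composite is $C^{me}F$ with $F=\prod_{i=0}^{m-1}F_{a_i,j_i}^{q^i}$. The pair $F$ satisfies \eqref{eq:small} for $q^m$. Its defect is $\frac{q^m-1}{q-1}\delta$, whose reduction to $\mu_{q^m-1}$ is $\delta_q$. Since the composite vanishes on $V_1$, we contradict Proposition \ref{prop:ineq}.
\end{proof}

\section{A polynomial attached to the marked curve}\label{sec:poly}

In this section and the next, we assume that $k_2=\Fbar$. We construct a polynomial $g(t)$ on each side, and show that its coefficients control specialization in $M_{1,n}$. We write $\cL(\Delta)$ for the Riemann--Roch space of a divisor $\Delta$ on $E$.

\subsection{An auxiliary function}

We begin on side $2$, where we still have to choose $M$. Number the punctures from $1$ to $n$, with the origin first. Let $M_0$ be a multiple of $4$ prime to $p$ with $M_0^2>2^np$. For $2\leq i\leq n$, choose in the fiber of $[M_0]$ above the $i$th puncture a point $P_i$ and a set $R_i$ of $2^ip$ other points. Put
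\begin{equation}\label{eq:divisors}
\begin{gathered}
D=\sum_{i=2}^n2^iP_i,\qquad s=\deg D,\qquad R=\bigcup_{i=2}^nR_i,\qquad \rho=\#R=ps,\\
\Delta=R-pD+p(s+2)O,\qquad \nu=\deg\Delta-2=p(s+2)-2.
\end{gathered}
\end{equation}
Fix a Legendre equation for $E_2$. Let $k_0$ be a finite field over which this equation, the points of $E_2[M_0]$, the $P_i$, and the points of $R$ are all defined.

A function $B\in\cL(\Delta)$ has at each $P\in R$ an expansion
\[ B=\frac{b_P}{t-t(P)}+b_P'+\cdots. \]

\begin{lem}\label{lem:B}
There are a multiple $M$ of $M_0$, prime to $p$, and a nonzero $B\in\cL(\Delta-W_1)$ with the following properties.
\begin{enumerate}[\upshape(a)]
\item For every $\rho\times\rho$ matrix $\Xi$ over $k_0$, the matrix $\operatorname{diag}(b_P)\,\Xi+\operatorname{diag}(b_P')$ is invertible.
\item The map $\xi\mapsto C(B\xi)$ is injective on $H^0(E_2,\Omega(R+W_1+O))$.
\item We have $[M]=[M_0]$ on $E_2(k_0)$, and $\dv B$ is a balanced divisor on the cusps of $[M]$.
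\end{enumerate}
\end{lem}

\begin{proof}
Write $\dv B=-\Delta+W_1+Z_0+\dots+Z_\nu$. The points $Z_1,\dots,Z_\nu$ are arbitrary, and they determine $Z_0$ and the line spanned by $B$. This gives a surjective morphism $E_2^\nu\to|\Delta-W_1|$. We show that (a) and (b) hold on a nonempty open subset of $E_2^\nu$.

Condition (a) is a finite intersection of open conditions. It holds whenever $b_P=0$ and $b'_P\neq0$ for all $P\in R$. Such a $B$ exists because $\Delta-W_1-R$ has degree $2p-1$ and so has no base points.

For (b), let $\mathcal B$ be the sheaf of locally exact forms in $\Omega(\Delta+R+O)$. With $\mathrm{Fr}$ the absolute Frobenius, local expansions give an exact sequence
\[ 0\to\cO((s+2)O-D)\to\mathrm{Fr}_*\cO(\Delta)\xrightarrow{\ \dd\ }\mathcal B\to0. \]
The first term has degree $2$, so $h^0(\mathcal B)=\deg\Delta-2=\nu$. Hence no nonzero section of $\mathcal B$ vanishes at $\nu$ general points $Z_1,\dots,Z_\nu$. If $C(B\xi)=0$, then $B\xi$ is a section of $\mathcal B$ vanishing at these points, so $\xi=0$.

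The points of order prime to $p\cdot\#E_2(k_0)$ are Zariski dense in $E_2$. So we can achieve (a) and (b) with $Z_1,\dots,Z_\nu$ of such orders. Choose $M_1\equiv1\pmod{p\cdot\#E_2(k_0)}$ killing these points, and put $M=M_0M_1$. Then $[M]=[M_0]$ on $E_2(k_0)$. The sum of $R-pD$ under the group law lies in $E_2[M_0]$, so $Z_0\in E_2[M]$. This gives (c).
\end{proof}

We use this $M$ in \S\ref{sec:units}. The points $P_i$, the points of $R$, and the $Z_j$ are cusps, so we may transport them to side $1$. By Lemma \ref{lem:balanced}, the function $B$ becomes a matched pair of units. On both sides, $B\in\cL(\Delta-W_1)$ and the punctures are $O,[M]P_2,\dots,[M]P_n$.

Property (a) will be used in the following form.

\begin{lem}\label{lem:survive}
On side $2$, let $J'$ be a space spanned by $k_0$-rational forms on $E$ with at most simple poles along $R$. Suppose that the residue map $J'\to k_2^R$ is bijective. Let $j\in\Z$, and let $\xi\in J'$. If the form $Bx^j\xi$ on the cover $x^N=t$ has no residues above $R$, then $\xi=0$.
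\end{lem}

\begin{proof}
At $P\in R$, write $\xi=\bigl(a_P/(t-t(P))+a_P'+\cdots\bigr)\dd t$. The residue of $Bx^j\xi$ at a point above $P$ is a nonzero multiple of
\[ b_P\Bigl(a_P'+\frac{j\,a_P}{N\,t(P)}\Bigr)+b_P'a_P. \]
By hypothesis, the expressions in parentheses are the entries of $\Xi\cdot(a_P)_P$ for a matrix $\Xi$ over $k_0$. Lemma \ref{lem:B}(a) gives $a_P=0$ for all $P$, so $\xi=0$.
\end{proof}

\subsection{The polynomial}

Let $K_E=C^{e_1}t^{\alpha}(t-\lambda)^{\beta}$ be the operator of Lemma \ref{lem:kill} for $N=w=1$. On both sides, put
\[ V_E=H^0(E,\Omega(R+W_0+W_1)),\qquad V^\flat=K_E(V_E). \]

\begin{lem}\label{lem:flat}
The following hold.
\begin{enumerate}[\upshape(a)]
\item The kernel of $K_E$ on $V_E$ is $k\omega$, and $\dim V^\flat=\rho+1$.
\item There is a nonzero $\xi^\flat\in V^\flat$ such that $B\xi^\flat$ has no residues along $R$. For any such form, $C(B\xi^\flat)=h\omega$ with $h\in\cL((s+3)O-D)$.
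\item On side $2$, the form $\xi^\flat$ is unique up to a scalar, and $h\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $V_E$ has dimension $\rho+2$. A form killed by $K_E$ has no residues along $R$ or at $W_1$, so it is holomorphic. Conversely, $K_E$ kills the odd form $\omega$. This proves (a).

The form $\xi^\flat$ exists by counting dimensions. By \eqref{eq:local} we have $V^\flat\subseteq H^0(E,\Omega(R+W_1+O))$, so
\[ B\xi^\flat\in H^0\bigl(E,\Omega(2R-pD+(p(s+2)+1)O)\bigr). \]
Applying \eqref{eq:local} again, and using the vanishing of the residues along $R$, gives (b).

On side $2$, the space $V^\flat$ is defined over $k_0$ and its residue map to $k_2^R$ is surjective. So it has a hyperplane to which Lemma \ref{lem:survive} applies with $j=0$. This gives uniqueness. Finally, $h\neq0$ by Lemma \ref{lem:B}(b).
\end{proof}

Fix such a $\xi^\flat$ on each side. Choose corresponding points $W\in E[4]$ with $2W=W_0$, and put $\tau=t(W)$. Translation by $W_0$ sends $t$ to $\lambda/t$ and $W$ to $-W$, so $\tau^2=\lambda$. Let $u$ be a function with
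\[ \dv u=4(s+3)\bigl((W)-(O)\bigr). \]
The units $u$ and $t-\tau$ are matched, by Lemma \ref{lem:balanced}.

Choose $d$ with $p^{d-1}>5(s+3)$. The even part $(uh)^+$ of $uh$ is a polynomial in $t$ of degree less than $p^{d-1}$. We define
\begin{equation}\label{eq:g}
g(t)=(t-\tau)^{p^{d-1}}(uh)^+.
\end{equation}
We write $g_i\in k_i^{p^d}$ for the vector of coefficients of $1,t,\dots,t^{p^d-1}$ in $g$ on side $i$.

\begin{lem}\label{lem:even}
The map $h'\mapsto(uh')^+$ is injective on $\cL((s+3)O)$. In particular, $g_2\neq0$.
\end{lem}

\begin{proof}
If $uh'$ is odd, then it vanishes to order at least $4(s+3)$ at $-W$. Since $u(-W)\neq0$, so does $h'$. This forces $h'=0$.
\end{proof}

\subsection{Recovering the curve}

Let $\fq_i\in M_{1,n}$ be the point defined by $U_i$.

\begin{prop}\label{prop:recover}
Suppose that every homogeneous polynomial over $\F_p$ that vanishes at $g_1$ also vanishes at $g_2$. Then $\fq_2$ lies in the closure of $\fq_1$.
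\end{prop}

\begin{proof}
Since $g_2\neq0$, we have $g_1\neq0$, and the projective point $[g_2]$ is a specialization of $[g_1]$ over $\F_p$. By the extension theorem for places, there is a valuation ring $\mathfrak o$ of $k_1$, with residue field identified with $k_2$, such that $[g_1]$ reduces to $[g_2]$.

By \eqref{eq:g}, the coefficients of $g$ include the block of coefficients of $(uh)^+$ and the same block multiplied by $-\tau^{p^{d-1}}$. Hence $\tau_1\in\mathfrak o$ reduces to $\tau_2$, and the line spanned by $(u_1h_1)^+$ reduces to the line spanned by $(u_2h_2)^+$. Therefore $\lambda_1=\tau_1^2$ reduces to $\lambda_2$. So the Legendre equation defines an elliptic curve over $\mathfrak o$ with fibers $E_1$ and $E_2$. Composing the identification of the special fiber with $-1$ if necessary, we may assume that $W$ reduces to $W$; this does not affect even parts.

Scale $u_1$ and $h_1$ to lie in $\mathfrak o[t,y]$ with nonzero reductions $\bar u$ and $\bar h$. Comparing divisors, $\bar u$ is a multiple of $u_2$. By Lemma \ref{lem:even}, the reduction $(\bar u\bar h)^+$ is nonzero, so it is a multiple of $(u_2h_2)^+$. By the same lemma, $\bar h$ is a multiple of $h_2$.

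Now $\dv h+(s+3)O=D+D'$, where $D'$ is effective of degree $3$. So, with a bar denoting reduction from side $1$, we have on $E_2$ the equality
\[ \sum_{i=2}^n2^i\,\overline{P_i}+\overline{D'}=\sum_{i=2}^n2^iP_i+D'. \]
Compare the binary expansions of the multiplicities at each point. The divisors of degree $3$ affect only the last two digits, so $\overline{P_i}=P_i$ for every $i$. Applying $[M]$, the punctures of $U_1$ reduce to those of $U_2$. We obtain a morphism $\operatorname{Spec}\mathfrak o\to M_{1,n}$ taking the generic point to $\fq_1$ and the closed point to $\fq_2$.
\end{proof}

\section{Determinants and stable ranks}

In this section, we verify the hypothesis of Proposition \ref{prop:recover} and deduce the main theorem. We keep the notation of \S\ref{sec:poly}.

\subsection{Setup}\label{sec:setup}

Let $r=p^m$, and let
\[ L=\sum_{l=0}^{p^d-1}X_lL^{(l)} \]
be a nonzero $r\times r$ matrix of linear forms over $\F_p$. We build an operator whose stable rank detects whether $L(g)$ is invertible.

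Choose $q_0=p^{f_0}>p^dr$. Put $N_0=q_0-1$, and put $j_a=aq_0/r-1$ for $1\leq a\leq r$, so that $1\leq j_a\leq N_0$. The integers
\begin{equation}\label{eq:distinct}
p^di+N_0l\qquad(1\leq i\leq r,\quad 0\leq l<p^d)
\end{equation}
are distinct modulo $q_0$, being congruent to $p^di-l$. So the Laurent polynomial
\[ A(x)=\sum_{a,i,l}L^{(l)}_{ai}\,x^{q_0j_a-p^di-N_0l}\in\F_p[x,x^{-1}] \]
is nonzero. Put $c=p^{e_1+1+d}$. Choose a multiple $f$ of $f_0$ such that $\F_{p^f}$ contains the roots of $A$ and $N=p^f-1>2cr$.

Let $Y$ be the cover $x^N=t$. Let $\Sigma\subset Y$ be the preimage of $R\cup\{O,W_0,W_1\}$, and put $V=H^0(Y,\Omega(\Sigma))$. The formula for $K_E$ also defines an operator on forms on $Y$. We set
\[ T_1=(C\,B)\circ K_E,\qquad T_2=C^{f_0}\,\frac{A(x)\,(t-\tau)^{p^{d-1}}\,u\,y}{(1-x^{N_0})^{q_0}\,t}. \]

Let $\cX_w$ be the space of forms on $Y$ that are regular outside $\Sigma$, with at most simple poles above $R$ and poles of order at most $w$ on the rest of $\Sigma$. Its subspace of forms regular above $R$ is $\cN_w$. Choose $w\geq1$ so that, on both sides, $\cX_w$ contains $T_2T_1(V)$ and the forms $T_2(x^{p^di}h\omega)$ for $1\leq i\leq r$. With $K$ as in Lemma \ref{lem:kill} for this $N$ and $w$, we set
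\[ T_3=\bigl(C^{e'}(1-t)^{-1}\bigr)\circ\bigl(C^{f-m}\,x(1-t)\bigr)\circ K,\qquad T=T_3T_2T_1. \]
Here $e'$ is a large integer with $p^{e'}c\equiv1\pmod N$.

By \eqref{eq:compose}, we have $T=C^eF$ for a pair of units $F$ that does not depend on $e'$ and has its poles in $\Sigma$. The roots of $A$ and of $1-x^{N_0}$ lie in $\mu_N$, so $F$ is matched by Lemma \ref{lem:balanced} and Proposition \ref{prop:matched}. We take $e'$ so large that \eqref{eq:small} holds and that
\[ J=T_3(\cX_w) \]
is contained in $V$, on both sides. Then
\begin{equation}\label{eq:TJ}
T(V)\subseteq J\subseteq V.
\end{equation}
All the functions occurring in $K_E$, $T_2$, and $T_3$ are invertible above $R$. So these three operators act bijectively on the residues of forms with at most simple poles there.

\subsection{Computing the stable rank}

We first see how $L$ enters.

\begin{lem}\label{lem:pencil}
The space $T_3(\cN_w)$ is spanned by $\eta_c,\eta_{2c},\dots,\eta_{rc}$. Moreover, for $v\in k^r$,
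\[ T_3T_2\Bigl(\sum_{i=1}^rv_i\,x^{p^di}h\omega\Bigr)=0\quad\text{if and only if}\quad L(g)v=0. \]
\end{lem}

\begin{proof}
We have $x(1-t)\eta_j=x^{j+1}\theta$. The operator $C^{f-m}$ sends this form to $x^a\theta$ if $j=ap^{f-m}-1$ with $1\leq a\leq r$, and to zero otherwise. So by Lemma \ref{lem:kill}(c) and \eqref{eq:eta}, there is $\varepsilon'\in k^\times$ with
\begin{equation}\label{eq:select}
T_3\eta_j=\begin{cases}\varepsilon'\eta_{ca},&\text{if $j=ap^{f-m}-1$ with $1\leq a\leq r$;}\\0,&\text{otherwise.}\end{cases}
\end{equation}
The first assertion now follows from Lemma \ref{lem:kill}(a).

For the second, note that the image under $T_2$ of the given form lies in $\cN_w$. By Lemma \ref{lem:kill}(b), we may compute it modulo odd forms and forms regular above $t=1$. Since $y\omega/t=\theta$, its even part is
\[ C^{f_0}\biggl(\frac{A(x)}{(1-x^{N_0})^{q_0}}\sum_iv_i\,x^{p^di}\,g(x^N)\,\theta\biggr). \]
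Now $q_0N_0$ divides $N-N_0$, so $x^N\equiv x^{N_0}$ modulo $(1-x^{N_0})^{q_0}=1-x^{q_0N_0}$. We may therefore replace $g(x^N)$ by $g(x^{N_0})$. The integers \eqref{eq:distinct} are distinct modulo $q_0$, so extracting the exponents divisible by $q_0$ gives
\[ \sum_{a=1}^r\bigl(L(g)v\bigr)_a^{1/q_0}\,\frac{x^{j_a}\theta}{1-x^{N_0}}=\sum_{a=1}^r\bigl(L(g)v\bigr)_a^{1/q_0}\sum_{\substack{1\leq j\leq N\\ j\equiv j_a\ (\mathrm{mod}\ N_0)}}\eta_j. \]
The $j_a$ are distinct modulo $N_0$, and $ap^{f-m}-1\equiv j_a\pmod{N_0}$. By \eqref{eq:select}, the operator $T_3$ kills this form exactly when $L(g)v=0$.
\end{proof}

Next we describe $J$. The space $\cX_w$ is a direct sum of $\mu_N$-eigenspaces, and $T_3$ permutes the eigenspaces of rational forms. Hence
\[ J=\bigoplus_{j=0}^{N-1}x^jJ_j \]
for spaces $J_j$ of forms on $E$. Call $j$ \defi{active} if $j\in\{c,2c,\dots,rc\}$.

\begin{lem}\label{lem:J}
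The following hold.
\begin{enumerate}[\upshape(a)]
\item If $j$ is not active, then the residue map $J_j\to k^R$ is bijective.
\item If $j$ is active, then $K_E$ maps $J_j$ bijectively onto $V^\flat$.
\item On side $2$, each $J_j$ is spanned by $k_0$-rational forms.
\end{enumerate}
In particular, $\dim J=\rho N+r$ on both sides.
\end{lem}

\begin{proof}
Forms in $\cX_w$ have arbitrary residues above $R$, so the same is true of $J$. The forms in $J$ with no such residues make up $T_3(\cN_w)$. By Lemma \ref{lem:pencil}, the map $J_j\to k^R$ is therefore surjective. Its kernel is spanned by $\theta/(1-t)$ if $j$ is active, and is zero otherwise. This proves (a).

Let $j$ be active, so that $0<j<N/2$, and let $\xi\in J_j$. Since $x^j\xi\in V$, we have $\ell_{W_0}(\xi)\geq-2j/N$ and $\ell_O(\xi)\geq2j/N$. Thus $\xi$ has at most a simple pole at $W_0$ and is regular at $O$, and so $\xi\in V_E$. The space $J_j$ has dimension $\rho+1$ and does not contain $\omega$. Now (b) follows from Lemma \ref{lem:flat}(a).

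Each eigenspace of $\cX_w$ has the shape $x^jH^0(E,\Omega(\Delta_j))$, with $\Delta_j$ supported on $R\cup\{O,W_0,W_1\}$. On side $2$, these points and the functions occurring in $T_3$ are defined over $k_0$. This gives (c).
\end{proof}

\begin{prop}\label{prop:rank}
We have the following.
\begin{enumerate}[\upshape(a)]
\item If $\det L(g_1)=0$, then $\srk(T\,|\,V)<\rho N+r$ on side $1$.
\item If $\det L(g_2)\neq0$, then $\srk(T\,|\,V)=\rho N+r$ on side $2$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:TJ}, the stable rank is at most $\dim J=\rho N+r$, with equality exactly when $T$ is injective on $J$. Since $c=p^{e_1+1+d}$, for forms $\xi_i$ on $E$ we have
\begin{equation}\label{eq:T1}
T_1\Bigl(\sum_{i=1}^rx^{ci}\xi_i\Bigr)=\sum_{i=1}^rx^{p^di}\,C(B\,K_E\xi_i).
\end{equation}

For (a), choose $v\neq0$ with $L(g_1)v=0$. By Lemma \ref{lem:J}(b), there are $\xi_i\in J_{ci}$ with $K_E\xi_i=v_i^p\xi^\flat$. Then $\xi=\sum_ix^{ci}\xi_i$ is a nonzero element of $J$, and $T_1\xi=\sum_iv_ix^{p^di}h\omega$. By Lemma \ref{lem:pencil}, we have $T\xi=0$.

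For (b), let $\xi\in J$ satisfy $T\xi=0$. The form $T_1\xi$ has at most simple poles above $R$. Since $T_3T_2$ is bijective on these residues, they vanish. Thus $B\,K_E\xi$ has no residues above $R$. This condition is stable under $\mu_N$, and $K_E$ permutes the eigenspaces, so it holds for each eigencomponent of $\xi$ separately.

Suppose that $j$ is not active. By Lemma \ref{lem:J}(a) and (c), the operator $K_E$ maps $x^jJ_j$ bijectively onto a space $x^{j'}J'$ with $J'$ as in Lemma \ref{lem:survive}. By that lemma, the $j$th component of $\xi$ is zero.

Hence $\xi=\sum_ix^{ci}\xi_i$ with $\xi_i\in J_{ci}$, and each $B\,K_E\xi_i$ has no residues along $R$. By Lemma \ref{lem:flat}(c), we have $K_E\xi_i=v_i^p\xi^\flat$ for some $v\in k_2^r$. Now \eqref{eq:T1} and Lemma \ref{lem:pencil} give $L(g_2)v=0$. So $v=0$, and $\xi=0$ by Lemma \ref{lem:J}(b).
\end{proof}

\begin{thm}\label{thm:relations}
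Every homogeneous polynomial $\Phi$ over $\F_p$ that vanishes at $g_1$ also vanishes at $g_2$.
\end{thm}

\begin{proof}
Suppose that $\Phi(g_1)=0$ and $\Phi(g_2)\neq0$. Choose a coordinate $X_{l_0}$ that is nonzero at $g_2$. Every polynomial over $\F_p$ is the determinant of a matrix of polynomials of degree at most one over $\F_p$ \cite{Val}. Apply this to $\Phi|_{X_{l_0}=1}$. Add an identity block to make the size a power $r\geq\deg\Phi$ of $p$, and homogenize the entries using $X_{l_0}$. We obtain a matrix $L$ of linear forms with
\[ \det L=X_{l_0}^{\,r-\deg\Phi}\,\Phi. \]
By Proposition \ref{prop:rank}, the operator $T=C^eF$ of \S\ref{sec:setup} has smaller stable rank on side $1$ than on side $2$. Since $F$ is matched and satisfies \eqref{eq:small}, this contradicts Proposition \ref{prop:ineq}.
\end{proof}

\subsection{Proof of main result}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
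The specialization theorem shows that (i) implies (iii).

Assume (iii). Since $\Pi(\fq_1)$ is topologically finitely generated, its surjections onto each finite quotient of $\Pi(\fq_2)$ form a finite nonempty set. An element of the inverse limit of these sets is a surjection $\Pi(\fq_1)\to\Pi(\fq_2)$. This gives (ii).

Assume (ii), and let $m$ be the index of the image. By Riemann--Hurwitz, the prime-to-$p$ abelianization of the image has rank $mn+1$, while that of $\Pi(\fq_1)$ has rank $n+1$. So $m=1$, and the homomorphism is surjective.

Let $\fq$ be a closed point in the closure of $\fq_2$. Composing with specialization gives a surjection $\Pi(\fq_1)\to\Pi(\fq)$. By Theorem \ref{thm:relations} and Proposition \ref{prop:recover}, the point $\fq$ lies in the closure of $\fq_1$. Such points $\fq$ are dense in the closure of $\fq_2$, so (i) holds.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:isom}}]
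The tame fundamental group of a hyperbolic curve determines its type \cite{T03}. Now apply Theorem \ref{thm:main} to an isomorphism and to its inverse.
\end{proof}

\section{Examples}

We finish with an illustration of the method and one of the theorem.

\subsection{The invariant differential}

The form $C(\omega)$ vanishes only for the finitely many supersingular values of $\lambda$. After a twist, the dependence on $\lambda$ disappears. Taking $q=p$ in \eqref{eq:kill} gives
\[ \bigl(t(t-\lambda)\bigr)^{(p+1)/2}\omega=\Bigl(\frac{t(t-\lambda)}{y}\Bigr)^p(t-1)^{(p-1)/2}\,\dd t. \]
The right-hand side is exact, so it is killed by $C$ for every $\lambda$. This uniformity is what allows us to use the same operators on two curves that are not yet known to be related.

\subsection{Graphs of Frobenius}

Let $E$ be an elliptic curve over $\F_p$ with Frobenius endomorphism $\pi$. Let $P$ be its generic point, viewed over an algebraic closure of $\F_p(E)$. For $a\geq1$, put
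\[ U_a=E\smallsetminus\{O,P,\pi^aP\}. \]
Each $U_a$ defines the generic point of a curve in $M_{1,3}$.

The differences of the three punctures are maps $E\to E$ of degrees $1$, $p^a$, and $\#E(\F_{p^a})$. Up to order and scaling, this triple depends only on the point of $M_{1,3}$. For $b>a$, both $p^b$ and $\#E(\F_{p^b})\geq(p^{b/2}-1)^2$ exceed $p^a$. So these curves in $M_{1,3}$ are distinct. By Theorem \ref{thm:main}, for $a\neq b$ there is no open homomorphism $\pi_1^{\mathrm t}(U_a)\to\pi_1^{\mathrm t}(U_b)$, although the $U_a$ all have the same completion and the same number of punctures.

\end{document}
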